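\documentclass{amsproc}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\inn}{\mathfrak{i}}
\newcommand{\cEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
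\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Cherednik algebras of symplectic surfaces]
{Cherednik Algebras and Calogero--Moser Varieties of Symplectic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct Cherednik algebras with complex parameters for every affine
symplectic surface $X$ such that $H^1(X,\CC)=0$ and the Poisson bracket
extends by zero to a compactification of $X$. Their completions give the
universal deformation of $\CC[S_n]\ltimes A^{\otimes n}$ for any
quantization $A$ of $X$. We show that for $\hbar=0$ they are finite over
their centers and satisfy the Satake isomorphism, and that generically they
are endomorphism algebras of bundles of rank $n!$ on smooth affine symplectic
deformations of $\Hilb_n(X)$. For very general parameters these
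Calogero--Moser varieties classify the stably free ideals of the quantized
surface. This proves the conjectural picture proposed by Etingof and Oblomkov
in 2003.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct Cherednik algebras with complex parameters for
affine symplectic surfaces, and compute their centers at $\hbar=0$.

Let $X$ be an affine symplectic surface with $H^1(X,\CC)=0$. Choose a
deformation quantization $A_+$ of $X$, and put $A=A_+[\hbar^{-1}]$ and
$A(n)=\CC[S_n]\ltimes A^{\otimes n}$. Etingof and Oblomkov \cite{EO} showed
that for $n>1$ the universal formal deformation of $A(n)$ has one parameter
$k$ in addition to the parameters $c$ of $A$. For $X=\CC^2$ this deformation
is the rational Cherednik algebra. They conjectured
(\cite{EO}, Section 6, Remark 2) that the main features of this example
persist whenever the Poisson bracket extends to a compactification of $X$ and
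vanishes on the divisor $D$ at infinity. The conjecture has four parts.

(a) The formal deformation comes from an algebra $A(n,\hbar,c,k)$ whose
parameters are complex numbers.

(b) For $\hbar=0$ this algebra is finite over its center. Generically it is
the endomorphism algebra of a bundle of rank $n!$ on a smooth affine
symplectic deformation of $\Hilb_n(X)$, the Calogero--Moser variety of $X$.

(c) The spherical subalgebra is a quantization of this center.

(d) The Calogero--Moser varieties parametrize the stably free ideals of
$A(1,\hbar,c)$.

We prove all four statements (Theorem \ref{main}). The divisor $D$ may be
singular, reducible or nonreduced, and the compactification need not be a del
Pezzo surface. The conjecture was stated informally, so let us say in what
form we obtain it. Our algebras are given by finitely many generators and
relations, whose coefficients are algebraic functions of $\hbar,c,k$. The PBW
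property holds outside a countable union of subvarieties which do not meet
the hypersurface $\hbar=0$. The generic statement in (b) holds on a Zariski
open set, and (d) holds for very general $(\hbar,c)$, with $k=\hbar$.

Such results were known in cases where explicit presentations are available,
for instance for $\CC^2$ and Kleinian singularities \cite{EG,BW,BGK}; see
also \cite{Ob} for the torus. The closest work is that of Rains \cite{R1}.
For smooth $D$ he deformed the spherical subalgebra by means of elliptic
difference operators. He listed as open problems the generic smoothness of
the commutative fibers, their relation to moduli of sheaves, the dependence
of the family on all of its parameters, and the case of singular $D$. We
answer the corresponding questions for the algebras constructed here. Other
earlier results are discussed in remarks in the text.

The construction goes as follows. We quantize the compactified surface,
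keeping $D$ commutative. Using the Procesi bundle, we turn the resulting
crossed product into a quantization of the Hilbert scheme of the compactified
surface. The parameter $k$ is then introduced by regluing this quantization,
as if conjugating it by the power $L^{k/\hbar}$ of a line bundle. Since the
Hilbert scheme is projective, global sections give a graded algebra with
components of finite rank, and Artin's approximation theorem applies to it.
Finally, we show that at $\hbar=0$ the reglued Hilbert scheme is a moduli
space of sheaves on the quantized surface, which leads to (d).

\section{Deformations of sheaves of algebras}

Below $R$ denotes a complete local noetherian $\CC$-algebra with maximal
ideal $\mm$ and residue field $\CC$. A deformation over $R$ is a compatible
system of flat deformations over the rings $R/\mm^i$, which we identify with
its limit. Tensor products of deformations are completed, and sheaves are
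taken in the Zariski topology. A small extension is a surjection of Artinian
rings with one-dimensional kernel.

We will use the following facts without comment; they are proved by induction
on $i$. A map of deformations which is bijective modulo $\mm$ is bijective.
If $F$ deforms a coherent sheaf $F_0$ and $H^{>0}(U,F_0)=0$, then
$H^{>0}(U,F)=0$ and $H^0(U,F)$ deforms $H^0(U,F_0)$. Call a two-sided ideal
\emph{flat} if the quotient by it is flat over $R$. A flat ideal deforming
the ideal of a Cartier divisor is locally generated, on either side, by any
of its elements lifting the equation of the divisor. In particular, it is an
invertible bimodule.

\subsection{Extension of deformations}

\begin{lemma}\label{epi}
Let $A\to B$ be a homomorphism of algebras such that $B\otimes^L_AB=B$, and
let $A_R$ be a deformation of $A$.

(i) The homomorphism deforms to a homomorphism from $A_R$ to a deformation
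$B_R$ of $B$. This pair is unique up to a unique isomorphism.

(ii) Let $z\in A_R$ satisfy $za=\alpha(a)z$ for an automorphism
$\alpha\equiv 1 \bmod \mm$ of $A_R$. Then $zB_R=B_Rz$.
\end{lemma}

\begin{proof}
(i) The hypothesis gives $HH^*(B,B)=HH^*(A,B)$. So the restriction map of
Hochschild complexes $C^{\ge1}(B,B)\to C^{\ge1}(A,B)$ has an acyclic cone.
This cone controls the liftings of the pair along small extensions. Indeed,
if the product and the homomorphism are lifted as linear maps, then the
associator and the failure of multiplicativity form a cocycle in
$C^3(B,B)\oplus C^2(A,B)$, and the two preceding cohomology groups describe
the liftings and their automorphisms. This proves (i). It also shows that a
derivation of $B$ vanishing on $A$ is zero.

(ii) By (i), $\alpha$ extends to an automorphism $\beta\equiv1$ of $B_R$. The
map $\delta(b)=zb-\beta(b)z$ vanishes on $A_R$ and satisfies
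$\delta(bb')=\delta(b)b'+\beta(b)\delta(b')$. Its leading $\mm$-adic term is
a derivation of $B$ vanishing on $A$. Hence $\delta=0$.
\end{proof}

\subsection{Twisting by a line bundle}

Let $W$ be a smooth connected projective variety with
$H^{>0}(W,\cO_W)=0$, and $L$ a line bundle on $W$. Let $R=\CC[[\hbar,c]]$,
where $c$ is a finite set of variables. Let $\cQ$ be a deformation of $\cO_W$
over $R$ which is commutative modulo $\hbar$. Then $\hbar^{-1}[\,,\,]$
induces a Poisson bivector $\pi$ on $\cQ/\hbar$, and we write $\pi^\sharp$
for the associated map from relative 1-forms to vector fields. Assume that
$\pi$ is generically nondegenerate on $W$.

\begin{proposition}\label{twist}
There is a deformation $\cQ^L$ of $\cO_W$ over $R[[k]]$, obtained by regluing
$\cQ[[k]]$ over an affine cover by automorphisms
$\phi_{\alpha\beta}\equiv1\bmod k$, with the following properties.

(i) The $\phi_{\alpha\beta}$ preserve all flat ideals of $\cQ$. Modulo
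$\hbar$ they are products of exponentials of vector fields
$k\pi^\sharp\eta$, with $\eta$ closed.

(ii) The bundle $L$ extends to the formal Poisson scheme $(W,\cQ^L/\hbar)$.
The Kodaira--Spencer class of $\partial/\partial k$ for this scheme is
$\pm\pi^\sharp c_1(L)$, where $c_1(L)\in H^1(\Omega^1)$.
\end{proposition}

\begin{proof}
1. For a nonempty affine open set $U$ let $\Der(U)$ be the Lie algebra of
$R$-linear derivations of $\cQ|_U$. Let $\inn(U)$ be its ideal formed by the
derivations $\hbar^{-1}\ad a$, $a\in\cQ(U)$. The center of $\cQ(U)$ is $R$,
since the leading term of a central element is a Casimir function and hence
is constant. So $\inn(U)=\cQ(U)/R$. Constant presheaves on $W$ have no higher
\v Cech cohomology, because all intersections are nonempty. Therefore
$\check H^{>0}(\inn)=\check H^{>0}(\cQ)=0$ for any finite affine cover.

2. For $g\in\cQ(U)^\times$ we have $\Ad g\equiv1\bmod\hbar$, so
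$$
\theta(g)=\hbar^{-1}\log\Ad g
$$
is a derivation. Modulo $\hbar$ it equals $\pi^\sharp d\log g$. Let $\gamma$
be conjugation by $\Ad g$ on $\Der(U)$. Then
$(\gamma-1)v=-\ad(v(g)g^{-1})\in\hbar\,\inn(U)$. As
$\log\gamma=\hbar\ad\theta(g)$, we get $[\theta(g),\Der(U)]\subset\inn(U)$.
By the Campbell--Hausdorff formula,
$\theta(gg')\equiv\theta(g)+\theta(g')$ modulo $\inn(U)$.

3. Since $H^2(\cO_W)=0$, the bundle $L$ deforms to a locally free
$\cQ$-module. Let $g_{\alpha\beta}$ be its transition functions. By step 2,
the automorphisms $\exp(k\theta(g_{\alpha\beta}))$ form a cocycle modulo the
normal subgroups $\exp(k\,\inn[[k]])$. If the cocycle condition holds modulo
$k^j$, then its failure in order $j$ is a \v Cech 2-cocycle with values in
$\inn$. By step 1 it can be removed by multiplying by
$\exp(k^jv_{\alpha\beta})$, $v_{\alpha\beta}\in\inn$. In the limit we obtain
a cocycle
$$
\phi_{\alpha\beta}\in\exp(k\theta(g_{\alpha\beta}))\exp(k\,\inn[[k]]).
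$$
A flat ideal $I$ satisfies $I\cap\hbar\cQ=\hbar I$, so it is preserved by
$\inn$ and by all $\theta(g)$. This proves (i).

4. Work modulo $\hbar$. The Kodaira--Spencer cocycle is
$\partial_k\phi_{\alpha\beta}\circ\phi_{\alpha\beta}^{-1}
=\pi^\sharp\kappa_{\alpha\beta}$, where
$\kappa_{\alpha\beta}=d\log g_{\alpha\beta}+da_{\alpha\beta}$ for some
functions $a_{\alpha\beta}$. As $\pi^\sharp$ is injective, $\kappa$ is a
cocycle. The bundle $L$ extends, with transition functions
$g'\equiv g\bmod k$. Then $\kappa-d\log g'$ is a 1-cocycle of exact forms.
Exact forms are functions modulo constants, so it is a coboundary as in
step~1.
\end{proof}

\begin{remark*}
Modulo $\hbar$ this is the deformation of a Poisson variety studied by
Hitchin \cite{Hi} and Fiorenza--Manetti \cite{FM}; in the symplectic case it
is the twistor deformation of \cite{Ka}. For quantizations of symplectic
varieties the analogous operation is the shift of the period of \cite{BK}.
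\end{remark*}

\section{Quantization of the surface}\label{surface}

From now on $X$ is a smooth connected affine surface with a symplectic form
$\omega$, and $H^1(X,\CC)=0$. We assume that $X$ is open in a smooth
projective surface $\bar X$, and that $\omega^{-1}$ extends to a bivector
$\sigma$ on $\bar X$ vanishing on $\bar X\setminus X$. Let $D=\sum m_jD_j$ be
the divisor of $\sigma$.

The surface $\bar X$ has $H^1(\bar X,\CC)=0$ and a nonzero effective
anticanonical divisor, so it is rational. The classes of the $D_j$ are
linearly independent, since a relation between them would give a class in
$H^1(X,\CC)$. By \cite{Go}, $D$ is connected and there is an ample divisor
$H=\sum a_jD_j$ with all $a_j>0$. We replace $H$ by a multiple so that
$H^{>0}(\cO(mH))=0$ for $m\ge0$ and $\bigoplus_m H^0(\cO(mH))$ is generated
in degree 1.

\subsection{Framed deformations}

If $D$ is smooth, it is an elliptic curve. In this case we put
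$R_0=\CC[[\tau]]$ and let $D_{R_0}$ be the completion of an algebraic
one-parameter deformation of $D$ with nonzero Kodaira--Spencer class.
Otherwise we put $R_0=\CC$. For an $R_0$-algebra $R$ we write $D_R$, or just
$D$, for the base change.

\begin{definition}
A \emph{framed deformation} of $\bar X$ over $R$ is a deformation $\cO_R$ of
$\cO_{\bar X}$ as a sheaf of associative algebras, together with a
homomorphism $\cO_R\to\cO_{D_R}$ deforming the restriction to $D$.
\end{definition}

\begin{proposition}\label{framed}
There is a universal framed deformation $\cO_{\hbar,c}$. Its base is a power
series ring $R_1=\CC[[\hbar,c]]$, and $\tau$, if present, is one of the
variables $c$. The commutative deformations form the hypersurface $\hbar=0$.
The elements $\hbar^{-1}[a,b]$ induce the bracket $\sigma$ on $\bar X$, and
generate the kernel of the map to $\cO_D$.
\end{proposition}

\begin{proof}
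Liftings along small extensions are controlled by the Gerstenhaber--Schack
complex \cite{GS} of Hochschild cochains of positive degree with values in
$\cO(-D)$. Its cohomology in degrees $1,2,3$ gives automorphisms, liftings
and obstructions. By the Hochschild--Kostant--Rosenberg theorem, this
cohomology is $\bigoplus_{p\ge1}H^{*-p}(\Lambda^pT(-D))$. We have
$\Lambda^2T(-D)=\cO$ and $T(-D)=\Omega^1$. As $\bar X$ is rational, the
cohomology is concentrated in degree 2, where it equals
$\CC\sigma\oplus H^1(T(-D))$. So the universal deformation exists and its
base is smooth over $R_0$.

Commutative framed deformations are controlled in the same way by $T(-D)$.
Hence they form a smooth hypersurface, and we let $\hbar$ be its equation.
The elements $\hbar^{-1}[a,b]$ vanish on $D$ and induce a nonzero section of
$\Lambda^2T(-D)$. We rescale $\hbar$ to make it equal to $\sigma$. The last
statement follows from Nakayama's lemma.
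\end{proof}

Let $I_j$ be the kernel of $\cO_{\hbar,c}\to\cO_{D_j}$. It is a flat ideal.
For $i\ne j$, both $I_iI_j$ and $I_jI_i$ are contained in the flat ideal of
$D_i+D_j$ and have the same reduction, so they are equal to it. For
$E=\sum e_jD_j$ we can thus define an invertible bimodule
$\cO_{\hbar,c}(E)=\prod I_j^{-e_j}$. Put
$$
\hat\sA_1=\bigoplus_{m\ge0}H^0(\bar X,\cO_{\hbar,c}(mH)).
$$
This is a graded algebra whose components are free $R_1$-modules of finite
rank. The section $1$ in degree one is a central element, denoted by $z$.

\begin{remark*}
Filtered quantizations coming from a compactification were introduced by
Kontsevich \cite{Ko}. Noncommutative deformations of all anticanonical
rational surfaces were constructed by Rains \cite{R2}. We use framed
deformations because we need their universal property.
\end{remark*}

\subsection{Versality}

\begin{proposition}\label{versal}
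Let $A_+$ be any deformation quantization of $X$, $A=A_+[\hbar^{-1}]$, and
$b=\dim H^2(X,\CC)$. There is a local homomorphism
$\psi:R_1\to\CC[[\hbar,t_1,\dots,t_b]]$ such that the base change of
$\cO_{\hbar,c}(X)$ equals $A_+$ for $t=0$, and the classes of its derivatives
in the $t_i$ form a basis of $HH^2(A)$.
\end{proposition}

\begin{proof}
1. Commutative deformations of $X$ are trivial, so the bracket on
$\cO_{\hbar,c}(X)/\hbar$ gives a formal family of symplectic forms $\omega_c$
on $X$. We claim that $[\omega]$ and the derivatives of $[\omega_c]$ at $c=0$
span $H^2(X,\CC)$.

Let $g_{\alpha\beta}$ be the transition functions of a line bundle on
$\bar X$. Regluing by $1+\epsilon\,\sigma^\sharp d\log g_{\alpha\beta}$ gives
a first order framed deformation. The bivector $\sigma$ extends to it and
vanishes on $D$, so it is proportional to the bracket of Proposition
\ref{framed}. On $X$ write $d\log g_{\alpha\beta}=\eta_\beta-\eta_\alpha$.
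After trivializing the deformation by the fields $\sigma^\sharp\eta_\alpha$,
the symplectic form becomes $\omega\pm\epsilon\,d\eta_\alpha$. The form
$d\eta_\alpha$ is a curvature of the line bundle. Thus our span contains the
image of $H^2(\bar X,\CC)$.

The quotient of $H^2(X,\CC)$ by this image is $H_1(D,\CC)$. Suppose that it
is not zero. Then any reduced projective curve homeomorphic to $D$ has
$h^1(\cO)>0$, by the exponential sequence. On the other hand,
$h^1(\cO_{D'})=h^0(\cO(D'-D))$ for every divisor $0<D'\le D$. So $D$ is
reduced, $h^1(\cO_D)=1$, and $D$ coincides with its seminormalization. Thus
$D$ is a nodal curve of arithmetic genus one. If it is singular, it is a
cycle of rational curves (its dualizing sheaf is trivial), and
$H_1(D,\CC)=\CC$. This space is spanned by the image of $[\omega]$, because
$\omega$ has nonzero integral over a small torus around a node. If $D$ is
smooth, the residues of $[\omega]$ and $\partial_\tau[\omega_c]$ are a
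holomorphic form on $D$ and its Gauss--Manin derivative. They span
$H^1(D,\CC)$, and the claim follows.

2. Replace $\hbar$ by $(1+c_0)\hbar$, where $c_0$ is a new variable. By step
1 there is a linear subspace $C$ of the space of parameters $(c_0,c)$ on
which the derivative of the class of the symplectic form is an isomorphism
onto $H^2(X,\CC)$. For $t\in C$ write the product on $\cO(X)[[\hbar,t]]$ as
$\mu(t)=\mu_0+\hbar\nu(\hbar,t)$, where $\mu_0$ is the usual product. The
Poisson cohomology of $X$ is its de Rham cohomology. Hence any Hochschild
2-cocycle of $\cO(X)$ whose skew-symmetric part is a Poisson cocycle can be
written as
\begin{equation}\label{decomp}
\partial_v\nu(0,0)+[\nu(0,0),\xi]+[\mu_0,\eta],
\end{equation}
where $v\in C$, $\xi$ is a vector field, $\eta$ is a 1-cochain, and $[\,,\,]$
is the Gerstenhaber bracket.

3. We may assume that the product of $A_+$ equals $\mu(0)$ modulo $\hbar^2$.
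Suppose that it equals $\mu(t^0)$ modulo $\hbar^m$, where $m\ge2$ and
$t^0\in\hbar C[[\hbar]]$. The difference in order $m$ is a Hochschild
cocycle. By the Jacobi identity its skew-symmetric part is a Poisson cocycle,
so it has the form (\ref{decomp}). We remove it by adding $\hbar^{m-1}v$ to
$t^0$ and conjugating by $\exp(\pm\hbar^{m-1}\xi)$ and $1\pm\hbar^m\eta$. In
the limit, $A_+$ has the product $\mu(t^0)$. We define $\psi$ by the family
$\mu(t^0+t)$.

The leading term of a 2-cocycle of $A$ has the form (\ref{decomp}) for the
same reason. By successive approximation, the classes of the derivatives of
$\mu$ span $HH^2(A)$. This space has dimension $b$ over $\CC((\hbar))$
(\cite{EO}, Section 4), so they form a basis.
\end{proof}

\begin{remark*}
Steps 2 and 3 are the usual argument for comparing star products \cite{BCG}.
\end{remark*}

\section{Quantization of the Hilbert scheme}\label{hilbert}

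Let $\bar Y=\bar Y^{(n)}=\Hilb_n(\bar X)$ and $Y=\Hilb_n(X)$. In this section
$n\ge2$. If $w$ is a local equation of $D_j$, then $w(x_1)\cdots w(x_n)$ is a
local equation of a reduced divisor $\cD_j\subset\bar Y$. Put
$\cD=\sum m_j\cD_j$ and $\cH=\sum a_j\cD_j$. The bundle $\cO(\cH)$ is
globally generated, and is the pullback of an ample bundle on $S^n\bar X$.

We recall the results of Haiman \cite{Ha} and Bridgeland--King--Reid
\cite{BKR}. There is a vector bundle $\cP$ of rank $n!$ on $\bar Y$, the
Procesi bundle, such that for every affine open $U\subset\bar X$
$$
R\End(\cP|_{\Hilb_nU})=\CC[S_n]\ltimes\cO(U)^{\otimes n}.
$$
The functor $R\Hom(\cP,-)$ identifies the derived category of quasicoherent
sheaves on $\Hilb_nU$ with that of modules over this algebra. If
$e\in\CC[S_n]$ is the symmetrizer, then $e\cP=\cO_{\bar Y}$. By the
projection formula,
\begin{equation}\label{vanish}
H^*(\bar Y,\cEnd\,\cP(m\cH))=\CC[S_n]\otimes H^0(\bar X,\cO(mH))^{\otimes n},
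\quad m\ge0,
\end{equation}
concentrated in degree zero.

\begin{proposition}\label{transfer}
There is a deformation $\cQ$ of $\cO_{\bar Y}$ over $R_1$, and a deformation
of $\cP$ to a right $\cQ$-module, such that for all affine open
$U\subset\bar X$
$$
\End_\cQ(\cP|_{\Hilb_nU})=\CC[S_n]\ltimes\cO_{\hbar,c}(U)^{\otimes n}.
$$
The ideals of the $\cD_j$ deform to flat ideals of $\cQ$. Modulo $\hbar$,
$\cQ$ is the structure sheaf of the relative Hilbert scheme of $\cO_{0,c}$,
and its Poisson bivector $\pi$ satisfies $\operatorname{div}(\pi^n)=\cD$.
\end{proposition}

\begin{proof}
Let $W\subset\Hilb_nU$ be affine and open. Restriction of scalars along
$\CC[S_n]\ltimes\cO(U)^{\otimes n}\to\End(\cP|_W)$ corresponds to the direct
image under an open embedding. So it is fully faithful on derived categories,
which is the hypothesis of Lemma \ref{epi}. We obtain a deformation $\cB(W)$
of $\End(\cP|_W)$ with a homomorphism from
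$\CC[S_n]\ltimes\cO_{\hbar,c}(U)^{\otimes n}$. By uniqueness, it does not
depend on $U$. Applying the lemma to inclusions $W'\subset W$ gives
restriction maps, which are transitive by uniqueness. Thus $\cB$ is a
deformation of $\cEnd\,\cP$. We put $\cQ=e\cB e$, and deform $\cP$ to
$\cB e$.

The sets $\Hilb_nU$ such that $I_j$ has a generator $w$ on $U$ cover
$\bar Y$. By Lemma \ref{epi}(ii), $w^{\otimes n}$ generates a two-sided ideal
of $\cB$. Multiplying it by $e$ on both sides, we get the required flat
ideal.

Modulo $\hbar$ the deformation of each $U$ is trivial, and hence so is that
of $\Hilb_nU$. The gluing agrees with that of the relative Hilbert scheme on
symmetric functions, and therefore everywhere. On the locus of reduced
subschemes $\pi$ is the sum of $n$ copies of the bracket of the surface. The
formula for $\operatorname{div}(\pi^n)$ follows, as the Hilbert--Chow map is
crepant.
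\end{proof}

Now fix an ample line bundle $L$ on $\bar Y$ and consider $\cQ^L$. By
Proposition \ref{twist}(i), the ideals of the $\cD_j$ extend to it. The
inverse powers of their product prescribed by $\cH$ are bimodules
$\cQ^L(m\cH)$. Since $\Ext^{>0}(\cP,\cP)=0$, the isotypic components of $\cP$
extend uniquely to $\cQ^L$. Put
$$
\hat\sA_n=\bigoplus_{m\ge0}\Hom_{\cQ^L}(\cP,\cP\otimes\cQ^L(m\cH)).
$$
By (\ref{vanish}), this is a graded algebra whose components are free
$\CC[[\hbar,c,k]]$-modules of finite rank. It has a central element $z$ of
degree one, and
\begin{equation}\label{kzero}
\hat\sA_n/k=\CC[S_n]\ltimes\bigoplus_m(\hat\sA_1)_m^{\otimes n}.
\end{equation}

Let $\hat T=\Spec\CC[[c,k]]$. By Grothendieck's existence theorem,
$\cQ^L/\hbar$ defines a smooth projective scheme $\bar Y_{\hat T}$, with a
bundle $\cP$, divisors $\cD_j$ and a Poisson bivector $\pi$. The equality
$\operatorname{div}(\pi^n)=\cD$ is preserved by regluing. So the complement
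$Y_{\hat T}$ of $\cD$ is symplectic over $\hat T$.

\begin{proposition}\label{affine}
(i) The first order deformation of $Y$ in the direction of $k$ is nontrivial.

(ii) The generic fiber of $Y_{\hat T}$ is affine.
\end{proposition}

\begin{proof}
Let $g$ be a nonconstant map from a smooth complete curve $C$ to the special
or the geometric generic fiber of $Y_{\hat T}$. The symplectic form gives a
map $g^*T\to g^*\Omega^1\to\Omega^1_C$, which vanishes on $T_C$. By
Proposition \ref{twist}(ii), this map sends the Kodaira--Spencer class
$\kappa$ of $\partial/\partial k$ to $\pm c_1(g^*L)\ne0$. So $g^*\kappa$ does
not come from $H^1(C,T_C)$. As $Y$ contains complete curves, this proves (i).

On the other hand, $\partial/\partial k$ extends to the algebraic closure of
the function field of $\hat T$. If $C$ maps to the geometric generic fiber,
compare local lifts of this derivation to $C$ and to the fiber. We find that
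$g^*\kappa$ is the image of the Kodaira--Spencer class of $C$, a
contradiction. So this fiber contains no complete curves. By (\ref{vanish}),
$\cO(\cH)$ remains globally generated on $\bar Y_{\hat T}$, so $Y_{\hat T}$
is proper over an affine space. Hence its generic fiber is finite over an
affine space.
\end{proof}

\begin{remark*}
Symplectic reflection algebras were realized as endomorphisms of a quantized
Procesi bundle by Losev \cite{Lo}. Part (ii) is a version of the generic
affineness of twistor deformations \cite{Ka}.
\end{remark*}

\section{Deformations of ideal sheaves}

Let $n\ge0$. Let $Z\subset\bar X\times\bar Y$ be the universal subscheme and
$\cI$ its ideal.

\begin{definition}
A \emph{Hilbert family} of a framed deformation $\cO_R$ is a commutative
deformation $\bar Y_R$ of $\bar Y$, together with a deformation of $\cI$ to a
left module over $\cO_R\boxtimes\cO_{\bar Y_R}$.
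\end{definition}

We denote the deformed module again by $\cI$. It is flat over $\bar Y_R$, and
we write $\cI_y$ for its fibers.

\begin{proposition}\label{moduli}
A Hilbert family exists and is unique up to isomorphism. Any deformation to
an $\cO_R$-module of the ideal of $\xi\in\bar Y$ is isomorphic to $\cI_y$ for
a unique point $y\in\bar Y_R(R)$ lifting $\xi$.
\end{proposition}

\begin{proof}
As $\bar X$ is rational, the relative Ext sheaves of $(\cI,\cI)$ over
$\bar Y$ in degrees $0,1,2$ are $\cO_{\bar Y}$, $T_{\bar Y}$ and $0$.
Consider a small extension and an affine open $W\subset\bar Y$. We can lift
$W$, and then lift $\cI$ over $W$. Two such liftings are related by a unique
isomorphism of the liftings of $W$. This is covered by an isomorphism of
modules, unique up to $1+\epsilon\,\cO(W)$. So the liftings of the sets $W$
glue, and the modules glue uniquely because
$H^2(\cO_{\bar Y})=H^1(\cO_{\bar Y})=0$. For the last statement, note that
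the liftings of $y$ and those of $\cI_y$ are torsors over the same space
$T_\xi\bar Y$, and that $\cI_y$ has only scalar automorphisms.
\end{proof}

The restriction $\cO_D\otimes\cI$ is a coherent sheaf on the projective
scheme $D\times\bar Y_R$. Let $\Sigma$ be the closed set where its fiber has
dimension greater than one. Let $Y_R\subset\bar Y_R$ be the complement of the
image of $\Sigma$.

\begin{theorem}\label{compare}
Let $n\ge2$. There is an isomorphism $f:R_1\to\CC[[c,k]]$, with
$f(\hbar)\equiv0$ and $f(c)\equiv c$ modulo $k$, which identifies the Hilbert
family $\bar Y_{R_1}$ with $\bar Y_{\hat T}$. The set $\Sigma$ is finite over
$\bar Y_{\hat T}$, and $\cO_D\otimes\cI$ is invertible outside of it. The
divisor $\cD_j$ is the image of $\Sigma\cap(D_j\times\bar Y_{\hat T})$ with
its reduced structure. In particular, $Y_{R_1}=Y_{\hat T}$.
\end{theorem}

\begin{proof}
1. Let $Z_D=Z\cap(D\times\bar Y)$. It is a Cartier divisor in the
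Cohen--Macaulay variety $Z$, which is finite over $\bar Y$. So $Z_D$ has no
embedded points, it has codimension 2 in $D\times\bar Y$, and its ideal
$\cJ\subset\cO_{D\times\bar Y}$ equals $\cI/\cI(-D)$. The pairs $(p,\xi)$
with $\xi$ reduced are dense in $Z_D$, since the divisor of nonreduced
subschemes is irreducible and is not contained in $\cD$.

Near such a pair we can write $\xi=(x_1,\dots,x_n)$, and $Z_D$ is given by
$x_1=p$. The first component of any vector field $\pi^\sharp\eta$ vanishes on
the subscheme $x_1\in D$. Hence these fields preserve $\cJ$ near such pairs,
and so everywhere. The same holds over $\CC[[c]]$. By Proposition
\ref{twist}(i), $Z_D$ and $\cJ$ extend flatly to $D\times\bar Y_{\hat T}$.

2. Krug and Sosna proved that for a surface with $p_g=q=0$ and $n\ge2$ the
Fourier--Mukai functor $D^b(\bar X)\to D^b(\bar Y)$ with kernel $\cI$ is
fully faithful (\cite{KrS}, Theorem 1.2). Therefore convolution with $\cI$
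gives an isomorphism
\begin{equation}\label{KS}
\Ext^*_{\bar X\times\bar X}(\cO_\Delta,\cO_\Delta(-D))\to
\Ext^*_{\bar X\times\bar Y}(\cI,\cI(-D)).
\end{equation}
The left hand side is concentrated in degree 2, where it equals
$$
\CC\sigma\oplus H^1(T(-D))\oplus H^2(\cO(-D)).
$$
The first two summands form the tangent space to framed deformations. The
third one is $H^1(\cO_D)$, the tangent space to deformations of a line bundle
on $D$.

3. We claim that over each Artinian quotient $R$ of $\CC[[c,k]]$ there is, up
to isomorphism, a unique triple consisting of a framed deformation $\cO_R$, a
line bundle $N$ on $D_R$ deforming $\cO_D$, and a deformation of the map
$\cI\to\cJ$ to a map of $\cO_R\boxtimes\cO_{\bar Y_R}$-modules
$\cI_R\to N\otimes\cJ_R$. Here $\bar Y_R$ and $\cJ_R$ are those of step 1.

Consider a small extension. The pair $(\cO_R,N)$ lifts, and its liftings form
a torsor over the left hand side of (\ref{KS}). For a given lifting, the
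obstruction to lifting $\cI_R$ with its map lies in $\Ext^2(\cI,\cI(-D))$. To
compute it, one lifts the action and gluing maps linearly, compatibly with
the map to $N\otimes\cJ$, and takes the failure of the module axioms.
Changing the lifting of $(\cO_R,N)$ by a cocycle $\gamma$ changes this
failure by the action of $\gamma$ on $\cI$. This action represents the image
of $\gamma$ under (\ref{KS}) (cf.\ \cite{Low}). So the obstruction vanishes
for exactly one lifting of $(\cO_R,N)$. The lifting of $\cI_R$ is then
unique, as $\Ext^1(\cI,\cI(-D))=0$. This proves the claim.

We obtain a homomorphism $f:R_1\to\CC[[c,k]]$ for which $\bar Y_{\hat T}$ is
a Hilbert family. By uniqueness, modulo $k$ the triple consists of
$\cO_{0,c}$, the trivial bundle, and the universal ideal. This gives the
congruences for $f$.

4. Suppose that the coefficient of $k$ in $f(\hbar)$ is zero. Then the first
order deformation of $\bar X$ in the direction of $k$ is commutative. By
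Proposition \ref{moduli}, the corresponding deformation of $\bar Y$ is its
Hilbert scheme. As $X$ is affine, this deformation is trivial over $Y$,
contrary to Proposition \ref{affine}(i). So $f$ is an isomorphism.

5. We have $\cO_D\otimes\cI=N\otimes\cJ$. Since $Z_D$ has codimension 2, its
ideal needs at least two generators at each point of $Z_D$. So $\Sigma=Z_D$
as a set. For $k=0$, the divisor $\cD_j$ is defined by the zeroth Fitting
ideal of the direct image of the structure sheaf of
$Z_D\cap(D_j\times\bar Y)$, because its equation is the norm of the equation
of $D_j$. This property is preserved by regluing. Finally, $\cD_j$ is reduced,
being flat and proper over $\hat T$ with reduced special fiber.
\end{proof}

For $n=0$, the Hilbert family is a point. For $n=1$, the module $\cI$ is
locally given by two generators and one relation. So the first Fitting ideal
of $\cO_D\otimes\cI$ defines a flat deformation of the diagonal in
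$D\times\bar X$, which is the graph of an embedding $D_R\to\bar Y_R$. Thus
$\bar Y_R$ is a commutative framed deformation of $\bar X$, and $Y_R$ is the
complement of its ample divisor $H$. We conclude that for all $n\ge0$:

\smallskip
\emph{The generic fiber of $Y^{(n)}_{R_1}$ is affine. The sheaf
$\cO_D\otimes\cI_y$ is invertible outside a finite set for every $y$, and is
invertible if and only if $y\in Y^{(n)}_{R_1}$.}

\begin{remark*}
Moduli spaces of rank one sheaves deforming Hilbert schemes were constructed
by Nevins--Stafford \cite{NS} for planes and by Rains \cite{R2} in general.
For del Pezzo surfaces they were compared with Poisson deformations in
\cite{Hi,Li}. The idea of using the functor of \cite{KrS} to compare
deformations of $\bar X$ and $\bar Y$ appears in \cite{BFR}.
\end{remark*}

\section{Stably free ideals}\label{ideals}

Let $V=\CC[[u]]$, and let $\FF$ be the field of Puiseux series in $u$. Fix a
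local homomorphism $R_1\to V$ such that the image of $\hbar$ is nonzero and
all the varieties $Y^{(n)}_\FF$ are affine. In this section $\cO$ denotes the
base change of $\cO_{\hbar,c}$ to $V$. We replace $u$ by a root whenever
necessary. In particular, any $y\in\bar Y^{(n)}(\FF)$ is a $V$-point and
defines an $\cO$-module $\cI_y$.

Coherent $\cO$-modules behave like coherent sheaves on a formal scheme
(\cite{Ko}, Section 1; \cite{KS}, Chapter 1). Put $F(E)=\cO(E)\otimes F$ and
$$
\Gamma F=\varinjlim_m H^0(F(mH))[1/u],\qquad A=\Gamma\cO.
$$
For $m\gg0$ the module $F(mH)$ is globally generated and has no higher
cohomology, because this holds for coherent sheaves on $\bar X$. So $F$ has a
resolution by sums of modules $\cO(-mH)$, and $\Gamma$ is exact. It follows
that every finitely presented $A$-module has the form $\Gamma F$, and that
\begin{equation}\label{hom}
\Hom_A(\Gamma F,\Gamma G)=\varinjlim_m\Hom(F,G(mH))[1/u].
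\end{equation}
In particular, $\Gamma F(E)=\Gamma F$, and $\Gamma F=0$ if and only if $F$ is
killed by a power of $u\,\cO(-H)$. The same applies to right modules. We
write $F^*=\mathcal Hom(F,\cO)$. The derived reduction of $F$ modulo $u$ has
a class in $K_0(\bar X)$, which defines the rank and $c_1$ of $F$.

\begin{lemma}\label{basic}
(i) A dual module $G^*$ has no $u$-torsion, its reduction is torsion free,
and $G^*[1/u]$ is locally projective.

(ii) If $F[1/u]$ is locally projective, then $\Gamma F$ is projective.

(iii) The map $\cI_y\to\cI_y^{**}$ is injective, with cokernel finite over
$V$.

(iv) A map $\cI_y\to\cI_{y'}$ which is not divisible by $u$ is injective, has
cokernel free of finite rank over $V$, and induces an isomorphism of double
duals.
\end{lemma}

\begin{proof}
(i) Locally $G^*$ is the kernel of a map $\cO^a\to\cO^b$. So $\cO^a/G^*$ has
no $u$-torsion, and the reduction of $G^*$ embeds in a free sheaf. A finitely
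generated $\cO(U)$-module without $u$-torsion has the same projective
dimension as its reduction. Hence $\cO(U)[1/u]$ has global dimension at most
2, and second syzygies over it are projective.

(ii) Let $0\to G\to P\to F\to0$ be exact, where $P$ is a sum of modules
$\cO(-m_0H)$. Choose a presentation $P_1\to P_0\to F^*\to0$ by right modules
of the same kind. For $m\gg0$ the sheaves $P_i\otimes G(mH)$ have no higher
cohomology. As $\bar X$ has dimension 2, this gives
$H^1(F^*\otimes G(mH))=0$. After inverting $u$, the functor $F^*\otimes-$ is
exact and equals $\mathcal Hom(F,-)$. So the natural map $F\to F(mH)$ lifts
to $P(mH)$ after inverting $u$. Thus $\Gamma F$ is a summand of the free
module $\Gamma P$.

(iii) The module $\cI_y$ is locally free outside a finite set, and has no
sections with finite support. A coherent module with finite support is finite
over $V$.

(iv) The reduction is a nonzero map between ideals of finite colength, so it
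is injective with cokernel of finite length. This gives the first two claims.
The third one holds because sections of $\cO$ extend uniquely across finite
sets.
\end{proof}

\begin{lemma}\label{refl}
The module $\cI_y[1/u]$ is locally projective if and only if
$y\in Y^{(n)}(\FF)$.
\end{lemma}

\begin{proof}
1. If $\cI_y[1/u]$ is locally projective, then $\cO_D\otimes\cI_y$ is locally
free on $D_\FF$. It has rank one outside a finite set, so it is invertible,
and $y\in Y^{(n)}(\FF)$.

2. Let $Q$ be a coherent module, free of finite rank $d$ over $V$, such that
$Q[1/u]$ is absolutely simple. Let $w$ generate $\cO(-D)$ near its support.
We claim that $wQ=0$.

Suppose not. Then $w$ acts invertibly on $Q[1/u]$. As $\cO(-D)[1/u]$ is
generated by commutators, we have $d\ge2$. Let $\mathfrak a\subset\cO$ be the
annihilator of $Q$, so that $(\cO/\mathfrak a)[1/u]$ is the matrix algebra of
size $d$. Consider the set
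$$
S=\{y\in\bar Y^{(d)}(\FF):\ \Hom(\mathfrak a,\cI_y)\ne0\}.
$$
It is closed. Indeed, a presentation of $\mathfrak a$ by modules $\cO(-mH)$
with large $m$ expresses this Hom as the kernel at $y$ of a map of vector
bundles on $\bar Y^{(d)}_V$.

By Proposition \ref{moduli}, a left ideal of $\cO$ whose quotient is free of
finite rank over $V$ is one of the modules $\cI_y$. This applies to
$\mathfrak a$. So for $y\in S$, Lemma \ref{basic} gives
$\mathfrak a\subset\cI_y\subset\mathfrak a^{**}=\cO$. Then $w$ is invertible
on $(\cO/\cI_y)[1/u]$, so $\cO_D\otimes\cI_y=\cO_D$ on $D_\FF$. Thus $S$ is a
complete subvariety of the affine variety $Y^{(d)}_\FF$, and is finite.

But the matrix algebra has infinitely many left ideals of codimension $d$.
Their preimages in $\cO$ define points of $S$. These points are distinct,
since an isomorphism between two such preimages extends to an automorphism of
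$\cO$, which is a scalar. This contradiction proves the claim.

3. Let $y\in Y^{(n)}(\FF)$ and $Q=\cI_y^{**}/\cI_y$. If $Q[1/u]\ne0$, then by
step 2 the kernel of $w$ on it is nonzero. As $w$ is injective on
$\cI_y^{**}$, the snake lemma gives a nonzero subsheaf of finite length in
the restriction of $\cO_D\otimes\cI_y$ to $D_\FF$. This is impossible for an
invertible sheaf on a Cohen--Macaulay curve. So $\cI_y[1/u]=\cI_y^{**}[1/u]$,
and Lemma \ref{basic}(i) applies.
\end{proof}

\begin{theorem}\label{BW}
The map $y\mapsto\FF\otimes\Gamma\cI_y$ is a bijection from
$\bigsqcup_{n\ge0}Y^{(n)}(\FF)$ to the set of isomorphism classes of nonzero
stably free left ideals of $\FF\otimes A$.
\end{theorem}

Stably free modules are always understood to be finitely generated.

\begin{proof}
1. Let $y\in Y^{(n)}(\FF)$. By Lemmas \ref{basic} and \ref{refl},
$M=\Gamma\cI_y$ is a nonzero projective module. By (\ref{hom}) there is a map
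$\cI_y\to\cO(mH)$ which is not divisible by $u$. It is injective, because its
reduction is. So $M$ is isomorphic to an ideal.

The surface $\bar X$ has a full exceptional collection of line bundles
\cite{HP}. They deform to an exceptional collection of $\cO$-modules, which
is full by Nakayama's lemma. Hence reduction identifies the Grothendieck
group of coherent $\cO$-modules with $K_0(\bar X)$. So
$[\cI_y]=[\cO]-n[\cO_p]$, where $p$ is a $V$-point of $D$. By Lemma
\ref{basic}(ii), applied to second syzygies, every $\Gamma F$ has a finite
projective resolution. Since $\Gamma\cO_p=0$, we get $[M]=[A]$ in $K_0(A)$.
Thus $M$ is stably free.

2. Conversely, let $M$ be a nonzero stably free ideal. Write $M^*=\Gamma G$
and put $F=G^*$. By (\ref{hom}), $\Gamma F=M$. The inclusion $M\subset A$
shows that $F$ has rank one. An isomorphism $M\oplus A^a\cong A^b$ comes from
a map $F\oplus\cO^a\to\cO(mH)^b$ whose kernel and cokernel are killed by a
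power of $u\,\cO(-H)$. So $c_1(F)$ is an integral combination of the $D_j$.
Replacing $F$ by $F(E)$, we may assume that $c_1(F)=0$. By Lemma
\ref{basic}(i), the reduction of $F$ is then the ideal of a finite subscheme.
So $F\cong\cI_y$ by Proposition \ref{moduli}, and $y\in Y^{(n)}(\FF)$ by
Lemma \ref{refl}.

3. Suppose that $\Gamma\cI_y\cong\Gamma\cI_{y'}$, where $y\in Y^{(n)}(\FF)$
and $y'\in Y^{(n')}(\FF)$. An isomorphism comes from a map
$\phi:\cI_y\to\cI_{y'}(E)$ which is not divisible by $u$. The reduction of
$\phi$ is injective. So the cokernel $Q$ of $\phi$ has no $u$-torsion, and it
is killed by a power of $\cO(-H)$. As the classes of the $D_j$ are
independent, $E$ is the cycle of $Q/uQ$. In particular, $E$ is effective, and
we can choose $\phi$ with $H\cdot E$ minimal.

By minimality, the restriction of $\phi$ to the generic fiber of each $D_j$
is nonzero. It is a map of line bundles on an integral curve, so
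$(Q/I_jQ)[1/u]$ is finite dimensional. The ideals $I_j$ are invertible and
commute, and a product of them kills $Q$. Hence $Q[1/u]$ is finite
dimensional, and $E=0$. By Lemma \ref{basic}(iv) and Lemma \ref{refl}, $\phi$
becomes an isomorphism after inverting $u$. So $Q=0$, and $y=y'$ by
Proposition \ref{moduli}.
\end{proof}

\begin{remark*}
The method of extending ideals to a projective surface was used in
\cite{BW,BGK,NS,DV}. The last two papers classify reflexive graded ideals of
Sklyanin algebras.
\end{remark*}

\section{Algebraization}

We write $\CC[x]^h$ for the ring of algebraic power series in a set of
variables $x$. Artin's approximation theorem (\cite{Ar}, Theorems 1.10 and
1.12) says the following. If a finite system of polynomial equations over
$\CC[x]^h$ has a solution in $\CC[[x]]$, then it has a solution in $\CC[x]^h$
which is congruent to the first one modulo any given power of $\mm$. The same
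holds for points of any functor which is locally of finite presentation. To
apply it, we need to express flatness by finitely many equations.

Let $\Lambda$ be a finite dimensional semisimple algebra, and $O$ a local
noetherian $\CC$-algebra with residue field $\CC$. Let $\sA$ be a graded
algebra with $\sA_0=O\otimes\Lambda$, given by finite dimensional
$\Lambda$-bimodules $V_1$ of generators and $V_2$ of relations, of positive
degrees. A \emph{presentation with syzygies} is, in addition, a complex of
graded modules
\begin{equation}\label{syz}
\sA\otimes_\Lambda V_3\to\sA\otimes_\Lambda V_2\to\sA\otimes_\Lambda V_1
\end{equation}
which is exact modulo $\mm$. Here the second map is given by the relations,
and $V_3$ is finite dimensional and of positive degrees.

\begin{lemma}\label{flat} (cf.\ \cite{Dr})
If $\sA$ has a presentation with syzygies, then all $\sA_m$ are free over
$O$, and (\ref{syz}) is exact.
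\end{lemma}

\begin{proof}
We use induction on $m$. In degree $m>0$, (\ref{syz}) is a complex of free
modules of finite rank which is exact modulo $\mm$. Such a complex is exact,
and the cokernel of its last map is free. This cokernel is $\sA_m$.
\end{proof}

Conversely, a flat graded deformation of a noetherian algebra has a
presentation with syzygies, obtained by lifting the first terms of a minimal
resolution of $\Lambda$. The condition that (\ref{syz}) is a complex is a
finite system of polynomial equations.

\begin{proposition}\label{alg}
The coordinates $\hbar,c$ can be chosen so that the following holds.

(i) The pair $(\hat\sA_1,z)$ is the base change of a pair $(\sA_1,z)$ defined
over $\CC[\hbar,c]^h$.

(ii) The Hilbert families and their open subsets $Y^{(n)}$ are defined over
$\CC[\hbar,c]^h$. For $n\ge2$, so are $\cD_j$ and $\cP$. We denote by
$\bar Y_{c,k}\supset Y_{c,k}$ these families with $k$ substituted for
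$\hbar$.

(iii) For $n\ge2$ there is a graded algebra $\sA_n$ over $\CC[\hbar,c,k]^h$,
having a presentation with syzygies and a central element $z$ of degree one,
such that
$$
\sA_n/k=\CC[S_n]\ltimes\bigoplus_m(\sA_1)_m^{\otimes n},\qquad
\sA_n/\hbar=\bigoplus_mH^0(\bar Y_{c,k},\cEnd\,\cP(m\cH)),
$$
compatibly with $z$ and $S_n$. On $e\sA_ne/(z-1,\hbar)$ the bracket
$\hbar^{-1}[\,,\,]$ is given by a bivector $\pi$ on $\bar Y_{c,k}$ with
$\operatorname{div}(\pi^n)=\cD$.
\end{proposition}

\begin{proof}
(i) The bimodule $\cO_D\otimes\cO_{\hbar,c}(H)$ is given by a line bundle on
$D_{R_1}$ and an automorphism of $D_{R_1}$ preserving the $D_j$. The framing
gives a homomorphism from $\hat\sA_1$ to the corresponding twisted
homogeneous coordinate ring \cite{AV}. Consider the following finite set of
data:

\begin{itemize}
\item a presentation with syzygies of an algebra which is commutative modulo
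$\hbar$, and a central element $z$ of degree one;
\item a line bundle, an automorphism and a homomorphism as above;
\item for each $j$, lifts of homogeneous generators of the ideal of $D_j$
which vanish on $D_j$, such that every product containing $a_j$ of them for
each $j$ is divisible by $z$.
\end{itemize}

Approximate these data modulo $\mm^2$ by algebraic ones. Homogeneous Ore
localization of the new algebra, modulo each power of $\mm$, gives a framed
deformation $\cO'$ with an invertible bimodule $\cO'(1)$. The last condition
says that $\cO'(-H)\subset z\,\cO'(-1)$. These flat ideals have the same
reduction, so they are equal. Hence the completion of the new algebra is
$\bigoplus H^0(\cO'(mH))$. Now $\cO'$ agrees with $\cO_{\hbar,c}$ modulo
$\mm^2$, so it is also universal, and it is commutative modulo $\hbar$. We
may therefore take it for $\cO_{\hbar,c}$.

(ii) A Hilbert family is given by a smooth projective scheme and a complex of
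three terms lifting the beginning of a resolution of $\cI$. The terms are
sums of modules $\cO(-aH)\boxtimes L^{-b}$. Any such lifting has a flat
cokernel. By approximation there is a Hilbert family over $\CC[\hbar,c]^h$.
By Proposition \ref{moduli} its completion is the given one. Then $\Sigma$ is
also defined over $\CC[\hbar,c]^h$. So are the $\cD_j$ by Theorem
\ref{compare}, because completion of an excellent base preserves reduced
subschemes. The isotypic components of $\cP$ deform uniquely, so they too are
algebraic by approximation.

(iii) Use $f(c)$ and $f(\hbar)$ from Theorem \ref{compare} as new coordinates
$c,k$ in $\CC[[\hbar,c,k]]$. This does not affect (\ref{kzero}). Now
$\hat\sA_n$ has all the required properties, and the right hand sides of the
two equalities are algebraic by (i) and (ii). Take as unknowns a presentation
with syzygies, the element $z$, the images of the generators in the two right
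hand sides, and $\pi$. The conditions are finitely many equations; it is
enough to impose the formula for the bracket on lifts of generators of the
spherical subalgebra. Take an algebraic solution congruent to the formal one
modulo $\mm$. The resulting algebra is flat by Lemma \ref{flat}, and the two
homomorphisms are isomorphisms because they are so modulo $\mm$.
\end{proof}

\section{Cherednik algebras}

The algebra $\sA_n$ is finitely presented. So it is defined over a smooth
irreducible affine variety $B_n$, which is an \'etale neighborhood of the
origin in the space with coordinates $\hbar,c,k$ (or $\hbar,c$ for $n=1$). We
shrink $B_n$ when necessary, and denote its points by their coordinates. Let
$A(n,\hbar,c,k)$ and $A(1,\hbar,c)$ be the fibers of $\sA_n/(z-1)$. These are
finitely presented algebras over $\CC$, with filtrations $F_m$ induced by the
grading.

\begin{theorem}\label{main}
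Let $X$ be as in Section \ref{surface}, and $n\ge2$.

(a) We have $A(1,0,0)=\cO(X)$ and
$A(n,\hbar,c,0)=\CC[S_n]\ltimes A(1,\hbar,c)^{\otimes n}$. The PBW property
$$
\dim F_mA(n,\hbar,c,k)=n!\,h^0(\bar X,\cO(mH))^n,\quad m\ge0,
$$
holds outside a countable union of closed subvarieties of $B_n$ which do not
meet the hypersurface $\hbar=0$. For every quantization $A_+$ of $X$, the
universal formal deformation of $A(n)$ is obtained from the family
$A(n,\hbar,c,k)$ by a formal substitution of $\hbar$ and $c$, completion, and
inversion of $\hbar$.

(b) The varieties $Y_{c,k}$ form a smooth family of symplectic varieties with
$Y_{0,0}=\Hilb_n(X)$, and $A(n,0,c,k)$ is the endomorphism algebra of a
vector bundle of rank $n!$ on $Y_{c,k}$. It is finite over its center
$Z(n,0,c,k)$, which equals $\cO(Y_{c,k})$. For $(c,k)$ in a dense Zariski
open set, $C(n,0,c,k)=\Spec Z(n,0,c,k)$ coincides with $Y_{c,k}$.

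(c) Multiplication by $e$ is an isomorphism $Z(n,0,c,k)\to eA(n,0,c,k)e$. The
$\hbar$-adic completion of $eA(n,\hbar,c,k)e$ is a deformation quantization
of $C(n,0,c,k)$, with the bracket given by the symplectic form of $Y_{c,k}$.

(d) Let $(\hbar,c)\in B_1$ be very general. Then the isomorphism classes of
nonzero stably free left ideals of $A(1,\hbar,c)$ are in bijection with
$\bigsqcup_{r\ge0}Y^{(r)}_{c,\hbar}$. The bijection is given by an algebraic
family of modules on each component. The component $r=0$ is a point, the
component $r=1$ is a deformation of $X$, and for $r\ge2$ the component is
$C(r,0,c,\hbar)$.
\end{theorem}

\begin{proof}
1. Let $T\subset B_n$ be the hypersurface $\hbar=0$. We may assume that it is
irreducible, and that the smooth projective family $\bar Y$, the relative
divisors $\cD_j$, the bundle $\cP$ and the bivector $\pi$ are defined over
it. We may also assume that $\operatorname{div}(\pi^n)=\cD$ and that
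$\cO(\cH)$ is globally generated. Then the groups
$$
\bigoplus_{m\ge0}H^i(\bar Y_T,\cEnd\,\cP(m\cH))
$$
are finitely generated modules over a polynomial ring over $\cO(T)$. For
$i>0$ they vanish at the origin by (\ref{vanish}), so we may assume that they
vanish. For $i=0$ we then get a finitely presented algebra which is flat over
$T$ and commutes with base change.

An isomorphism of finitely presented algebras over the local ring extends to
a neighborhood. So by Proposition \ref{alg}(iii) we may assume that this
algebra is $\sA_n/\hbar$. For the same reason we may assume the formula for
$A(n,\hbar,c,0)$ in (a).

2. By step 1, $A(n,0,c,k)=\End(\cP|_{Y_{c,k}})$, and its spherical subalgebra
is $\cO(Y_{c,k})$. The bundle $\cO(\cH)$ is globally generated and
$\cH^{2n}>0$. So $\cO(Y_{c,k})$ is finitely generated, and the map from
$Y_{c,k}$ to its spectrum is proper and birational. Hence $A(n,0,c,k)$ is
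finite over $\cO(Y_{c,k})$, and becomes a matrix algebra over the field of
fractions. A central endomorphism of $\cP$ is thus generically scalar, and
hence scalar. This gives the center and the Satake isomorphism.

The generic fiber of $Y_T$ is affine by Proposition \ref{affine}(ii) and
Theorem \ref{compare}. So are the fibers over a dense open set.

3. The homology of (\ref{syz}) over $T$ is a finitely generated module over
the noetherian algebra $\sA_n/\hbar$. It vanishes at the origin, so we may
assume that it vanishes. The terms and the cokernel are flat over $T$. Hence
(\ref{syz}) is exact at every point of $T$. By Lemma \ref{flat}, each
$(\sA_n)_m$ is locally free on a neighborhood of $T$ in $B_n$. Multiplication
by $z$ is injective on its fibers over $T$, and so on its fibers over a
neighborhood of $T$. Intersecting these neighborhoods for all $m$ gives the
PBW statement.

In particular, $\sA_n/(z-1)$ and its spherical subalgebra are flat at all
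points of $T$. By Proposition \ref{alg}(iii), the induced bracket on
$\cO(Y_{c,k})$ is $\pi$. So $\pi$ satisfies the Jacobi identity, and it is
nondegenerate on $Y_{c,k}$. This completes the proof of (b) and (c).

4. Let $A_+$ be a quantization of $X$, and $K=\CC((\hbar))$. Make the
substitution $\psi$ of Proposition \ref{versal}, complete at the origin, and
invert $\hbar$ modulo each power of the ideal $(t,k)$. We get a deformation
of $A(n)$ over $K[[t,k]]$. By \cite{EO}, Sections 3 and 6, we have
$HH^1(A(n))=0$ and
$$
HH^2(A(n))=HH^2(A)\oplus K.
$$
The summands correspond to the identity and to the class of a transposition
$s$. By Proposition \ref{versal}, the derivatives in $t$ give a basis of the
first summand. So the deformation is universal if the derivative in $k$ has a
nonzero component in the second one.

For $g\in S_n$, the groups $HH^i(\cO(X^n),\cO(X^n)g)$ vanish for $i$ less
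than the codimension of the fixed locus of $g$. In particular,
$HH^1(\cO(X^n),\cO(X^n)s)=0$. Hence
$HH^2(A_+^{\otimes n},A_+^{\otimes n}s)$ has no $\hbar$-torsion, and it
suffices to show that the component is nonzero modulo $\hbar$.

Modulo $\hbar$, the derivative in $k$ is the class of the deformation
$\End(\cP|_{Y_\epsilon})$ of $\CC[S_n]\ltimes\cO(X^n)$, where $Y_\epsilon$ is
the first order deformation of $Y$ in the direction of $k$. By Proposition
\ref{affine}(i), $Y_\epsilon$ is nontrivial. (The change of coordinates in
Proposition \ref{alg} does not affect this, as the deformations of $Y$ in the
directions of $c$ are trivial.) Suppose that the component of $s$ vanishes.
Then our deformation is given by an invariant bivector on $X^n$. Its
spherical subalgebra $\cO(Y_\epsilon)$ is commutative, so this bivector is
zero and the deformation is trivial. By Lemma \ref{epi}, the sheaf
$\cEnd\,\cP|_{Y_\epsilon}$ is then a trivial deformation, and so is its
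center $\cO_{Y_\epsilon}$. This contradiction proves (a).

5. The algebra $\sA_1$ and the Hilbert families for all $r$ are defined over
\'etale neighborhoods of the origin in $B_1$. All of them are defined over
some countable algebraically closed field $F\subset\CC$. Choose a line
through the origin on which no nonzero function on these neighborhoods,
defined over $F$, vanishes identically. This is possible, since there are
only countably many such functions. The line gives a homomorphism
$R_1\to\CC[[u]]$ satisfying the assumptions of Section \ref{ideals}. So
Theorem \ref{BW} gives (d) over $\FF$ for the corresponding $\FF$-point of
$B_1$. The modules $\Gamma\cI_y$ form an algebraic family, because they are
cokernels of the matrices over $A$ which appear in the proof of Proposition
\ref{alg}(ii).

Now let $b\in B_1(\CC)$ lie on no proper subvariety defined over $F$. The
fields $\FF$ and $\CC$ are algebraically closed and have the same
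transcendence degree over $F(B_1)$. So there is an $F$-isomorphism
$\FF\cong\CC$ taking our $\FF$-point to $b$. It also determines a point over
$b$ in each of the \'etale neighborhoods, and it carries the bijection of
Theorem \ref{BW} to the required one.
\end{proof}

Here are some surfaces to which the theorem applies.

1. Let $X$ be the complement of a smooth anticanonical curve in a del Pezzo
surface. This includes the complement of a smooth plane cubic, the example
singled out in \cite{EO}.

2. Let $X$ be the complement of a triangle of lines in a smooth cubic
surface. Here $D$ is a cycle of rational curves.

3. Let $X$ be the Danielewski surface $x^mz=p(y)$, where $m\ge1$ and $p$ is a
nonconstant polynomial with simple roots. The bivector
$x^m\partial_x\wedge\partial_y$ extends to a Hirzebruch surface of large
degree. Blowing up $m$ times along each of the curves $p(y)=0$ over $x=0$
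gives a compactification of $X$ with nonreduced $D$.

\begin{remarks}
1. The number of variables $c$ is $b_2(\bar X)$, plus one if $D$ is smooth.
It may exceed $b_2(X)$. The substitution in Theorem \ref{main}(a) selects
$b_2(X)$ parameters.

2. We have not proved that the PBW property holds at every point of a
neighborhood of the origin. We also have not identified our spherical
subalgebras with those of \cite{R1}, which are defined over a global
parameter space.

3. The approximation theorem gives no formulas for the relations. So the
problem of finding an explicit presentation for the complement of a plane
cubic (\cite{EO}, Section 6, Remark 3) is not solved here.
\end{remarks}

\end{document}
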